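\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\yes}{\mathsf{YES}}
\newcommand{\no}{\mathsf{NO}}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\trim}{trim}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}

\title{High-Accuracy Bipartite Matching Takes\\ About $\sqrt{\log n}/\eps$ Distributed Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many rounds of the LOCAL model does it take to find a $(1-\eps)$-approximate maximum matching? Low-diameter decompositions give $O(\log n/\eps)$ rounds on $n$-vertex graphs, and this is optimal for related problems such as vertex cover and independent set. For matching, the known lower bound is only the sum of $\Omega(1/\eps)$ and the $\Omega(\sqrt{\log n/\log\log n})$ bound of Kuhn, Moscibroda, and Wattenhofer [JACM'16].

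We show that neither bound is tight for bipartite graphs, and we determine the complexity at high accuracy. For every inverse polylogarithmic $\eps\le 1/\log n$, we prove that $O(\sqrt{\log n}/\eps)$ rounds suffice and that this is optimal up to a factor of $O(\sqrt{\log\log n})$. The same bounds hold for fractional matching and fractional vertex cover in all graphs. The algorithm never decomposes the graph, and the lower bound uses high-dimensional grids in place of graphs of high girth.
\end{abstract}

\section{Introduction}

Matching is one of the basic problems through which locality in distributed computing is studied. In the LOCAL model \cite{Lin92}, the vertices of an $n$-vertex graph exchange messages of arbitrary size with their neighbors in synchronous rounds. In the end, each vertex announces whether it is matched, and to whom. An exact maximum matching needs $\Omega(n)$ rounds even on a path. One therefore asks for a \emph{$(1-\eps)$-approximate} matching, whose size is at least $1-\eps$ times the maximum. The round complexity of this task measures how far a vertex must see in order to choose its partner almost optimally.

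\paragraph{Related work:} Israeli and Itai \cite{II86} computed a maximal matching, and so a $1/2$-approximation, in $O(\log n)$ rounds. Lotker, Patt-Shamir, and Pettie \cite{LPP15} reached a $(1-\eps)$-approximation in $O(\log n/\eps^3)$ rounds. For constant $\eps$ and maximum degree $\Delta$, $O(\log\Delta/\log\log\Delta)$ rounds are enough \cite{BCGS17}. Recently, Davies-Peck \cite{Dav26} obtained a constant-factor approximation in $O(\log n/\log^2\log n)$ rounds.

For small $\eps$, the best bound that we know of is $O(\log n/\eps)$. It is obtained by cutting the graph into pieces of low diameter \cite{LS93,MPX13} and solving each piece exactly. Kuhn, Moscibroda, and Wattenhofer (KMW) \cite{KMW16} used this approach for fractional packing and covering. For integral matching it gives a guarantee in expectation, and Chang and Li \cite{CL23} made it succeed with high probability at the cost of a $\mathrm{polylog}(1/\eps)$ factor.

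Chang and Li also proved that $\Omega(\log n/\eps)$ rounds are necessary for vertex cover, independent set, dominating set, and maximum cut. For vertex cover, a logarithmic lower bound holds even on bipartite graphs of bounded degree \cite{GS14}. Much less is known for matching. It requires $\Omega(1/\eps)$ rounds \cite{BKS19}, and it requires $\Omega(\min\{\log\Delta/\log\log\Delta,\sqrt{\log n/\log\log n}\})$ rounds for any constant ratio \cite{KMW16}. At $\eps=1/\log n$, for instance, these results place the complexity between $\Omega(\log n)$ and $O(\log^2 n)$.

\paragraph{Our contribution:} We improve both sides by a polynomial factor in $\log n$, and the two new bounds almost meet. In the example above, the answer for bipartite graphs is $\widetilde\Theta(\log^{3/2}n)$.

\begin{tcolorbox}
\begin{theorem}[\textbf{Main Result}]\label{thm:main}
Fix a constant $c\ge1$, and let $1/\log^c n\le\eps\le1/\log n$. The randomized LOCAL complexity of finding a $(1-\eps)$-approximate maximum matching in $n$-vertex bipartite graphs is
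\[
O\!\left(\frac{\sqrt{\log n}}{\eps}\right)\qquad\text{and}\qquad
\Omega\!\left(\frac1\eps\sqrt{\frac{\log n}{\log\log n}}\right).
\]
The algorithm is not given the bipartition. The lower bound holds even if it is given.
\end{theorem}
\end{tcolorbox}

Theorem~\ref{thm:main} follows from two more general statements and a standard rounding step.

\begin{theorem}[Upper bound]\label{thm:upper}
Let $0<\eps\le1/\log\log n$. On every $n$-vertex graph of maximum degree at most $\Delta$, a deterministic algorithm computes a $(1-\eps)$-approximate fractional matching and a $(1+\eps)$-approximate fractional vertex cover in
\[
O\!\left(\frac{\sqrt{\log\Delta}}{\eps}+\sqrt{\frac{\log\Delta\cdot\log n}{\eps}}+\log n\right)
\]
rounds. For $\eps\le1/\log n$, this is $O(\sqrt{\log\Delta}/\eps)$.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
Let $(\log n)/n\le\eps\le1/512$. On $n$-vertex bipartite graphs of maximum degree at most $\Delta$ with a given bipartition, every randomized algorithm for $(1-\eps)$-approximate matching needs
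\[
\Omega\!\left(\frac1\eps\sqrt{\min\left\{\log\Delta,\ \frac{\log n}{\log(\eps^{-1}\log n)}\right\}}\right)
\]
rounds. The same holds for the two fractional problems of Theorem~\ref{thm:upper}.
\end{theorem}

In the range of Theorem~\ref{thm:lower}, the two fractional problems thus have complexity exactly $\Theta(\sqrt{\log\Delta}/\eps)$ whenever $\eps\le1/\log n$ and $\Delta\le n^{1/\log(1/\eps)}$.

Two cases are not resolved here. The first is constant $\eps$, where the gap between roughly $\sqrt{\log n}$ and $\log n$ remains. Khoury and Schild \cite{KS26}, who nearly closed this gap for maximal independent set, list it as open for maximal matching and vertex cover. The second is integral matching in non-bipartite graphs, to which our lower bound applies but our algorithm does not.

\paragraph{Paper organization:} Section~\ref{sec:techniques} explains the ideas informally. Sections~\ref{sec:prelim} and~\ref{sec:table} fix notation and parameters. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Sections~\ref{sec:process} and~\ref{sec:local} prove Theorem~\ref{thm:upper}. Section~\ref{sec:round} rounds the fractional solution and concludes Theorem~\ref{thm:main}.

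\subsection{Further Related Work: First-Order Methods}

Area convexity \cite{She17} gives first-order methods with $O(\log n/\eps)$ outer iterations for optimal transport and bipartite matching \cite{JST19,AJJST22}. We start from an older tool, the proximal point method \cite{Roc76}, in its version with an entropy regularizer \cite{Eck93,Nem04}. Its convergence proof is classical. However, each of its steps is itself an optimization problem over the whole graph, so it is not a distributed algorithm. Our work lies in choosing a variant whose entire trajectory is determined locally. To prove this, we use exponential weights, as in the estimates of Combes and Thomas \cite{CT73} for resolvents and of Davies \cite{Dav87} for heat kernels.

\section{Our Techniques: Bypassing the Decomposition Barrier}\label{sec:techniques}

This section is informal, and the proofs do not depend on it.

\subsection{Background on Existing Algorithms}

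Take a bounded-degree expander and replace each edge by a path of length $\Theta(1/\eps)$, with a small constant. Deleting an $\eps$ fraction of the edges of this graph leaves a piece of diameter $\Omega(\log n/\eps)$. An algorithm that solves pieces in isolation therefore cannot do better.

The natural alternative is to iterate. Vertices raise their prices when they are overloaded, with a step size $\eta_y$. Edges change their weights multiplicatively in response to the prices, with a step size $\eta_x$. After $T$ steps, the usual analysis bounds the relative error by about
\begin{equation}\label{eq:informal}
\frac1T\left(\frac{\log\Delta}{\eta_x}+\frac1{\eta_y}\right).
\end{equation}

\subsection{The Step Size Barrier}

Steps that take one round are stable when $\eta_x\eta_y\lesssim1$ and $\eta_x\lesssim1$. Under the first condition alone, \eqref{eq:informal} would give $T=\sqrt{\log\Delta}/\eps$. The second condition stops the load of a vertex from exploding before its price can react, and it leads to $T=\log\Delta/\eps$. We cannot hope to simply drop it, because $O(\sqrt{\log\Delta})$ rounds for constant $\eps$ would contradict the KMW bound.

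\subsection{Our Key Contribution: Implicit Steps Are Local}

We take only $O(1/\eps)$ steps, with $\eta_x\approx\log\Delta$ and $\eta_y=1$. The steps are \emph{implicit}: the new weights respond to the new prices, and the new prices respond to the new weights. Together with a clipping rule, this keeps every load below a constant.

Each vertex simulates this process on a ball around itself. We compare its simulation with the true process. Because both runs have bounded loads, their difference in one step is controlled by a Laplacian system with weighted degrees $O(\log\Delta)$. Such a system describes a reversible random walk of about $\log\Delta$ steps, and in the $\ell_2$ sense such a walk travels a distance of only $\sqrt{\log\Delta}$. So the error created at the boundary of the ball advances by about $\sqrt{\log\Delta}$ per step.

Turning an $\ell_2$ bound into a bound at the center of the ball loses a factor polynomial in $n$. If we truncated each step separately, we would pay for this factor every time, and the radius would be multiplied by $\log n$. We instead follow the error in a single weighted norm through all the steps and pay once. Using $\ell_p$ in place of $\ell_2$ lowers this one-time cost further.

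\subsection{The Lower Bound: Tossing Many Coins at Once}

A graph of average degree at least $3$ has girth $O(\log n)$, which is less than the bound we want to prove. So we do not use tree-like views. We start from the familiar fact that two even paths look locally like two odd paths. For paths of length about $2\ell$, the matching numbers differ by a $\Theta(1/\ell)$ fraction. We then take $m$-th tensor powers, which preserves local indistinguishability. The relative gap becomes at least the statistical distance between $m$ fair coins and $m$ coins of bias $\Theta(1/\ell)$, which is $\Omega(\sqrt m/\ell)$. The same quantity governs parallel repetition of the odd cycle game \cite{FKO07,Raz11}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation:} The input is a simple graph $G=(V,E)$ with $n\ge4$ vertices and maximum degree at most $\Delta$, where $2\le\Delta\le n$. We write $\log$ for the base-two logarithm and $t^+$ for $\max\{t,0\}$. The ball $B_G(v,r)$ is the subgraph induced by the vertices within distance $r$ of $v$, rooted at $v$. For $x\in\mathbb R^E$, let $|x|=\sum_e x_e$ and $x(v)=\sum_{e\ni v}x_e$.

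\paragraph{Problem Definition:} Vertices have distinct $O(\log n)$-bit identifiers and know $n$, $\Delta$, and $\eps$. Message size and local computation are unbounded. A randomized algorithm must succeed with probability at least $1-1/n$. A \emph{fractional matching} is a vector $x\ge0$ with $x(v)\le1$ for all $v$. A \emph{fractional vertex cover} assigns nonnegative values to the vertices so that the endpoints of each edge sum to at least $1$.

\paragraph{Graph Theory:} Let $\mu=\mu(G)$ be the maximum size of a fractional matching. By duality, this is also the minimum size of a fractional vertex cover. In a bipartite graph, it is the size of a maximum matching. Putting $1/\Delta$ on every edge shows that $|E|/\Delta\le\mu$.

\begin{observation}\label{obs:trim}
For $x\ge0$, let $\trim(x)_{uv}=x_{uv}/\max\{1,x(u),x(v)\}$. Then $\trim(x)$ is a fractional matching, and $|\trim(x)|\ge|x|-\sum_v(x(v)-1)^+$. If $e^{-\theta}x\le\tilde x\le e^{\theta}x$ entrywise, then $|\trim(\tilde x)|\ge e^{-2\theta}|\trim(x)|$.
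\end{observation}
\begin{proof}
Feasibility is immediate. Charge the loss on each edge to an endpoint $v$ with the larger value of $x(v)$. A vertex is charged only if $x(v)>1$, and then by at most $x(v)(1-1/x(v))=x(v)-1$. For the last statement, each numerator and each denominator changes by a factor of at most $e^\theta$.
\end{proof}

We also use the $O(\log^*n)$-round algorithm for maximal independent set in graphs of bounded independence, applied to powers of paths and cycles.

\begin{proposition}[\cite{CV86,SW10}]\label{prop:spaced}
Consider a disjoint union of paths and cycles whose edges have distinct $O(\log n)$-bit names, and let $h\ge2$. In $O(h\log^*n)$ rounds, one can deterministically find a maximal set of edges whose pairwise distances in the line graph are at least $h$.
\end{proposition}

\paragraph{Probabilistic Tools:} We need two standard inequalities.

\begin{proposition}[Chernoff]\label{prop:chernoff}
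Let $X$ be a sum of independent Bernoulli variables, let $M\ge\E X$, and let $0<\eps\le1$. Then $\Pr[X\ge(1+\eps)M]\le e^{-\eps^2M/3}$ and $\Pr[X\le(1-\eps)\E X]\le e^{-\eps^2\E X/2}$.
\end{proposition}

\begin{proposition}[Paley--Zygmund]\label{prop:pz}
If $X\ge0$, $0<\E X^2<\infty$, and $0\le\theta\le1$, then $\Pr[X\ge\theta\E X]\ge(1-\theta)^2(\E X)^2/\E X^2$.
\end{proposition}

\section{Table of Parameters}\label{sec:table}

The first two rows concern the lower bound, and the others concern the algorithm.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|l|}
\hline
Parameter & Value & Role\\
\hline\hline
$m$ & $\left\lfloor\min\left\{\log\Delta,\frac{\log n}{\log(\eps^{-1}\log n)}\right\}\right\rfloor$ & Number of factors in the tensor power.\\ \hline
$\ell$ & $\lfloor\sqrt m/(128\eps)\rfloor$ & Half the length of a base path.\\ \hline\hline
$I$ & $\lceil18/\eps\rceil$ & Number of implicit steps.\\ \hline
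$\Lambda$ & $\ln\Delta+2$ & Step size of the edge weights.\\ \hline
$p$ & $2+(\ln n)/I$ & Exponent of the norm that measures errors.\\ \hline
$\lambda$ & $1/(p+7\sqrt{\Lambda p})$ & Decay rate of the weights in that norm.\\ \hline
$R$ & $\lceil(4I+\ln\Lambda)/\lambda\rceil$ & Radius of the ball that a vertex collects.\\ \hline
\end{tabular}
\end{center}

\section{The Hard Graphs and Their Characteristics}\label{sec:lower}

All graphs in this section are bipartite, and each vertex is labeled \emph{left} or \emph{right}.

\begin{definition}
Graphs $G$ and $H$ are \emph{$r$-equivalent} if there is a bijection $\phi$ between their vertex sets such that, for every $v$, the balls $B_G(v,r)$ and $B_H(\phi(v),r)$ are isomorphic as rooted labeled graphs.
\end{definition}

\begin{lemma}\label{lem:pair}
Let $m\ge1$ and $\ell\ge\max\{2,\sqrt m\}$ be integers, and let $N=(2\ell)^m$. There are $(\ell-1)$-equivalent graphs $G_\yes$ and $G_\no$, each with $2N$ vertices and maximum degree at most $2^m$, such that
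\[
\mu(G_\yes)=N\qquad\text{and}\qquad\mu(G_\no)\le\Big(1-\frac{\sqrt m}{32\ell}\Big)N.
\]
\end{lemma}

We first derive the lower bound from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $m$ and $\ell$ from Section~\ref{sec:table}. The assumptions on $\eps$ give $m\ge1$ and $\ell\ge\lfloor4\sqrt m\rfloor$. So Lemma~\ref{lem:pair} applies, and $\mu(G_\no)\le(1-4\eps)N$. We have $2^m\le\Delta$ and $2N\le(4\ell)^m\le(\eps^{-1}\log n)^m\le n$. Add isolated vertices to both graphs until they have $n$ vertices. Assign identifiers by a uniformly random permutation of $[n]$, and number the ports of each vertex at random.

Suppose that an algorithm runs in $T\le\ell-2$ rounds. For each of the $2N$ original vertices $v$, define a number $X_v$ from its output. For the matching problems, $X_v$ is half of the total value that $v$ reports on its edges. For vertex cover, it is the value of $v$. In both cases, truncate $X_v$ to $[0,1]$. Let $X=\sum_vX_v$. Then $0\le X\le2N$ always, and $(1-\eps)\mu\le X\le(1+\eps)\mu$ when the algorithm succeeds.

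The distribution of $X_v$ depends only on the isomorphism type of the ball of radius $T+1$ around $v$. Hence $\E X$ is the same in the two graphs. In $G_\yes$, it is at least $(1-1/n)(1-\eps)N\ge(1-\eps-1/n)N$. In $G_\no$, it is at most $(1+\eps)(1-4\eps)N+2N/n\le(1-3\eps+2/n)N$. Together these give $2\eps\le3/n$, which contradicts $\eps\ge(\log n)/n$. Therefore $T\ge\ell-1=\Omega(\sqrt m/\eps)$.
\end{proof}

\subsection{The Base Graphs}

Let $P_\yes$ consist of two disjoint paths on $2\ell$ vertices each. Let $P_\no$ consist of the following two disjoint paths:
\begin{itemize}
\item $P_{+1}$, with $\ell+1$ left vertices and $\ell$ right vertices;
\item $P_{-1}$, with $\ell-1$ left vertices and $\ell$ right vertices.
\end{itemize}

\begin{claim}\label{clm:base}
$P_\yes$ and $P_\no$ are $(\ell-1)$-equivalent.
\end{claim}
\begin{proof}
Let $r=\ell-1$. Each graph has $2\ell$ vertices on each side, two path ends on the left, and two path ends on the right. Every path has at least $2r$ edges. So a vertex at distance $j<r$ from one end is at distance more than $r$ from the other, and its ball is determined by $j$ and the side of the near end. Each such type occurs twice in each graph. The ball of any other vertex is a path of $2r$ edges centered at it, and is determined by the side of that vertex. By subtraction, the numbers of these vertices on each side also agree.
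\end{proof}

\subsection{The Tensor Powers}

The product $H_1\otimes\dots\otimes H_m$ has as its left vertices the $m$-tuples of left vertices, and as its right vertices the $m$-tuples of right vertices. Two tuples are adjacent if they are adjacent in every coordinate. Let $G_\yes=P_\yes^{\otimes m}$ and $G_\no=P_\no^{\otimes m}$. Each has $N$ vertices on each side and maximum degree at most $2^m$. The next two claims prove Lemma~\ref{lem:pair}.

\begin{claim}
$G_\yes$ and $G_\no$ are $(\ell-1)$-equivalent.
\end{claim}
\begin{proof}
Let $\mathbf v=(v_1,\dots,v_m)$ be a vertex of $H^{\otimes m}$. The graph $B_H(v_1,r)\otimes\dots\otimes B_H(v_m,r)$ is an induced subgraph of $H^{\otimes m}$. It contains every walk of length at most $r$ from $\mathbf v$, since such a walk projects to a walk of the same length in each coordinate. Thus the balls $B_H(v_j,r)$ determine the ball of radius $r$ around $\mathbf v$. Now apply the bijection of Claim~\ref{clm:base} in each coordinate.
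\end{proof}

\begin{claim}
$\mu(G_\yes)=N$ and $\mu(G_\no)\le(1-\sqrt m/(32\ell))N$.
\end{claim}
\begin{proof}
Applying the perfect matching of $P_\yes$ in every coordinate gives a perfect matching of $G_\yes$.

The graph $G_\no$ is the disjoint union of the graphs $P_{\sigma_1}\otimes\dots\otimes P_{\sigma_m}$ over $\sigma\in\{\pm1\}^m$. The graph indexed by $\sigma$ has $\prod_j(\ell+\sigma_j)$ left vertices and $\ell^m$ right vertices, and its smaller side is a vertex cover. Let $\sigma$ be uniform, and let $Z=\sum_j\sigma_j$. Then
\begin{equation}\label{eq:coins}
\frac{\mu(G_\no)}{N}\le\E\min\Big\{1,\prod_{j=1}^m\Big(1+\frac{\sigma_j}{\ell}\Big)\Big\}\le\E\min\{1,e^{Z/\ell}\}.
\end{equation}
We have $\E Z^2=m$ and $\E Z^4\le3m^2$. Proposition~\ref{prop:pz} gives $\Pr[Z^2\ge m/4]\ge3/16$, so $\Pr[Z\le-\sqrt m/2]\ge3/32$ by symmetry. On this event $e^{Z/\ell}\le1-\sqrt m/(3\ell)$, because $\sqrt m\le\ell$ and $e^{-t}\le1-2t/3$ for $0\le t\le1/2$. The claim follows.
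\end{proof}

\begin{remark}
The bound \eqref{eq:coins} holds for all $m$. Using $\min\{1,t\}\le\sqrt t$, its middle term is at most $(1-1/(8\ell^2))^m$. So $m=\Theta(\ell^2)$ gives any constant gap. This is a short proof of the $\Omega(\sqrt{\log n/\log\log n})$ bound of \cite{KMW16} for constant ratios.
\end{remark}

\section{The Implicit Process and Its Characteristics}\label{sec:process}

We now define a centralized process that runs for $I$ steps on the whole graph. Its state after step $i$ is a vector $Y^i\in\mathbb R^V$, which is the sum of the prices used so far. Let $\clip(t)=\min\{1,t^+\}$, applied entrywise. Start from $Y^{-1}=Y^0=0$, and for $i\ge0$ write
\begin{align*}
z^i&=Y^i-Y^{i-1}, & x^i_{uv}&=\tfrac1\Delta\,e^{\Lambda(i-Y^i_u-Y^i_v)}, & L^i_v&=s^i_v+x^i(v),\\
y^i&=\clip(z^i), & s^i_v&=e^{-\Lambda Y^i_v}.
\end{align*}
We call $z^i_v$ the \emph{price}, $s^i_v$ the \emph{slack}, and $L^i_v$ the \emph{load} of $v$. For $i=1,\dots,I$, let $Y^i$ be the minimizer over $Y\in\mathbb R^V$ of
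\[
\frac12\big\|Y-Y^{i-1}-y^{i-1}\big\|_2^2+\sum_vY_v+\frac1\Lambda\Big(\sum_{uv\in E}\frac1\Delta e^{\Lambda(i-Y_u-Y_v)}+\sum_ve^{-\Lambda Y_v}\Big).
\]
This function is differentiable and strongly convex, so the minimizer exists and is unique. Its gradient vanishes there, which means that
\begin{equation}\label{eq:price}
z^i_v=y^{i-1}_v+L^i_v-1.
\end{equation}
The definitions also give
\begin{equation}\label{eq:weights}
x^i_{uv}=x^{i-1}_{uv}\,e^{\Lambda(1-z^i_u-z^i_v)},\qquad s^i_v=s^{i-1}_v\,e^{-\Lambda z^i_v}.
\end{equation}
Let $\bar x$ and $\bar s$ be the averages of $x^i$ and $s^i$ over $i=1,\dots,I$. We need two facts about the process.

\begin{lemma}[Accuracy]\label{lem:accuracy}
The following hold:
\begin{itemize}
\item[(i)] $|\trim(\bar x)|\ge(1-4/I)\mu$;
\item[(ii)] $Y^I_u+Y^I_v\ge I-1$ for every edge $uv$;
\item[(iii)] $\sum_v(Y^I_v-1)^+\le(I+4)\mu$.
\end{itemize}
\end{lemma}

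\begin{lemma}[Locality]\label{lem:locality}
Fix a vertex $o$. Let $\widehat Y^i$ be the states of the process on the graph $B_G(o,R)$, run with the same $\Delta$ and $\Lambda$. Then $|Y^i_o-\widehat Y^i_o|\le1/(2\Lambda I)$ for all $i\le I$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Each vertex $v$ collects $B_G(v,R)$ and simulates the process on it, to within an additive error of $1/(2\Lambda I)$. By Lemma~\ref{lem:locality}, it obtains numbers $\widetilde Y^i_v$ with $|\widetilde Y^i_v-Y^i_v|\le1/(\Lambda I)$. It sends them to its neighbors, and the endpoints of each edge compute
\[
\tilde x_{uv}=\frac1I\sum_{i=1}^I\frac1\Delta e^{\Lambda(i-\widetilde Y^i_u-\widetilde Y^i_v)}.
\]
The fractional matching is $\trim(\tilde x)$, which takes one more round. We have $e^{-2/I}\bar x\le\tilde x\le e^{2/I}\bar x$. By Observation~\ref{obs:trim} and Lemma~\ref{lem:accuracy}(i), the size of the output is at least $e^{-4/I}(1-4/I)\mu\ge(1-\eps)\mu$.

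For the cover, vertex $v$ outputs $(\widetilde Y^I_v-2)^+/(I-7)$. The numerator lies between $Y^I_v-3$ and $(Y^I_v-1)^+$. So the output is feasible by Lemma~\ref{lem:accuracy}(ii), and its size is at most $\frac{I+4}{I-7}\mu\le(1+\eps)\mu$ by Lemma~\ref{lem:accuracy}(iii).

The algorithm takes $R+O(1)$ rounds. Since $\eps\le1/\log\log n$, we have $\ln\Lambda=O(I)$. Therefore
\[
R=O\big(Ip+I\sqrt{\Lambda p}\big)=O\big(\log n+I\sqrt\Lambda+\sqrt{\Lambda I\log n}\big).\qedhere
\]
\end{proof}

We prove Lemma~\ref{lem:accuracy} in the rest of this section and Lemma~\ref{lem:locality} in Section~\ref{sec:local}.

\subsection{The Loads Stay Bounded}

\begin{claim}\label{clm:load}
$L^i_v\le3$ for all $v$ and all $0\le i\le I$.
\end{claim}
\begin{proof}
We use induction on $i$. Since $x^0_e=1/\Delta$ and $s^0_v=1$, we have $L^0_v\le2$. Let $i\ge1$. If $z^i_v\le2$, then \eqref{eq:price} and $y^{i-1}_v\ge0$ give $L^i_v\le3$. Now suppose that $z^i_v>2$. By \eqref{eq:price}, every vertex $u$ has $z^i_u\ge-1$. So by \eqref{eq:weights}, the slack of $v$ and the weights of all edges at $v$ decrease in step $i$. Hence $L^i_v\le L^{i-1}_v\le3$.
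\end{proof}

\subsection{Proof of Lemma~\ref{lem:accuracy}}

For $x\in\mathbb R^E$ and $s,y\in\mathbb R^V$, consider the Lagrangian
\[
\Gamma(x,s;y)=|x|+\sum_vy_v\big(1-s_v-x(v)\big)=\sum_vy_v+\sum_{uv\in E}x_{uv}(1-y_u-y_v)-\sum_vs_vy_v.
\]
For a nonnegative vector $a$ and a positive vector $b$, let $D(a\|b)=\sum_j(a_j\ln(a_j/b_j)-a_j+b_j)$, with $0\ln0=0$. This quantity is nonnegative. Expanding it shows that
\begin{equation}\label{eq:three}
\sum_j(a_j-b'_j)\ln(b'_j/b_j)=D(a\|b)-D(a\|b')-D(b'\|b).
\end{equation}

\begin{claim}\label{clm:regret}
Let $x,s\ge0$, and write $D_i=D\big((x,s)\,\|\,(x^i,s^i)\big)$. Then
\[
I\cdot\Gamma(x,s;Y^I/I)-D_0/\Lambda\le I\cdot|\trim(\bar x)|+3\mu.
\]
\end{claim}
\begin{proof}
By the second form of $\Gamma$, together with \eqref{eq:weights} and \eqref{eq:three},
\[
\Gamma(x,s;z^i)-\Gamma(x^i,s^i;z^i)\le(D_{i-1}-D_i)/\Lambda.
\]
Let $y\in[0,1]^V$. By the first form of $\Gamma$ and \eqref{eq:price},
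\begin{align*}
\Gamma(x^i,s^i;z^i)-\Gamma(x^i,s^i;y)&=\langle y-z^i,\,z^i-y^{i-1}\rangle\\
&\le\tfrac12\|y-y^{i-1}\|_2^2-\tfrac12\|y-z^i\|_2^2\\
&\le\tfrac12\|y-y^{i-1}\|_2^2-\tfrac12\|y-y^i\|_2^2.
\end{align*}
The last step holds because clipping does not increase the distance to a point of $[0,1]^V$. Add the two bounds and sum over $i$. Since $\Gamma$ is affine in $(x,s)$ and in $y$, $\sum_iz^i=Y^I$, and $y^0=0$, we get
\[
I\cdot\Gamma(x,s;Y^I/I)-I\cdot\Gamma(\bar x,\bar s;y)\le D_0/\Lambda+\tfrac12\|y\|_2^2.
\]
Choose $y$ to be the indicator of $\{v:\bar x(v)>1\}$. By Observation~\ref{obs:trim},
\[
\Gamma(\bar x,\bar s;y)\le|\bar x|-\sum_v(\bar x(v)-1)^+\le|\trim(\bar x)|.
\]
By Claim~\ref{clm:load}, $\bar x/3$ is a fractional matching. So $\|y\|_2^2\le\sum_v\bar x(v)=2|\bar x|\le6\mu$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:accuracy}]
(i) Let $x$ be a maximum fractional matching, and let $s_v=1-x(v)$. Then $\Gamma(x,s;Y^I/I)=\mu$. All entries of $x$ and $s$ are at most $1$, so
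\[
D_0\le\big(\mu\ln\Delta-\mu+|E|/\Delta\big)+\sum_v(1-s_v)\le\mu\ln\Delta+2\mu=\Lambda\mu.
\]
Claim~\ref{clm:regret} gives $I\cdot|\trim(\bar x)|\ge(I-4)\mu$.

(ii) By Claim~\ref{clm:load}, $x^I_{uv}\le3$. Hence $I-Y^I_u-Y^I_v\le\ln(3\Delta)/\Lambda\le1$.

(iii) Let $t_v=(Y^I_v)^+$, and apply Claim~\ref{clm:regret} with $x=0$ and $s_v=e^{-\Lambda t_v}$. As $s_v=1$ whenever $Y^I_v\le0$,
\[
I\cdot\Gamma(0,s;Y^I/I)=\sum_vt_v(1-s_v),\qquad D_0=\frac{|E|}\Delta+\sum_v(1-s_v-\Lambda t_vs_v).
\]
Using $|\trim(\bar x)|\le\mu$, we obtain
\[
\sum_v\Big(t_v-\frac{1-e^{-\Lambda t_v}}{\Lambda}\Big)\le(I+3)\mu+\frac{|E|}{\Delta\Lambda}\le(I+4)\mu.
\]
Each summand is nonnegative and is at least $t_v-1$, so it is at least $(Y^I_v-1)^+$.
\end{proof}

\section{Locality of the Implicit Process}\label{sec:local}

Fix the vertex $o$, and let $w_v=e^{-\lambda\dist(o,v)}$. The process does not couple different connected components, so we may assume that $G$ is connected and has at most $n$ vertices. We measure errors in the norm
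\[
\|a\|_w=\Big(\sum_v|w_va_v|^p\Big)^{1/p}.
\]
Note that $|a_o|\le\|a\|_w$, and that $w_u\le e^\lambda w_v$ for adjacent $u$ and $v$. Our parameters satisfy
\begin{equation}\label{eq:params}
p\ge2,\qquad\lambda p\le1,\qquad49\Lambda\lambda^2p\le1,\qquad n^{1/p}\le e^I.
\end{equation}

\subsection{One Laplacian System at Most Doubles the Error}

\begin{lemma}\label{lem:resolvent}
Let $c\in\mathbb R^E$ be nonnegative, with $c(v)\le6\Lambda$ for all $v$. Let $a,g\in\mathbb R^V$ be nonnegative, and suppose that
\[
a_v+\sum_{u:\,uv\in E}c_{uv}(a_v-a_u)\le g_v\qquad\text{for all }v.
\]
Then $\|a\|_w\le2\|g\|_w$.
\end{lemma}
\begin{proof}
Multiply the inequality at $v$ by $w_v^pa_v^{p-1}$, sum over $v$, and apply H\"older's inequality on the right. This gives
\begin{equation}\label{eq:energy}
\|a\|_w^p+\sum_{uv\in E}c_{uv}T_{uv}\le\|g\|_w\|a\|_w^{p-1},\quad\text{where }T_{uv}=(a_v-a_u)\big(w_v^pa_v^{p-1}-w_u^pa_u^{p-1}\big).
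\end{equation}
The term $T_{uv}$ is symmetric in $u$ and $v$. Name the endpoints so that $a_v\ge a_u$. We claim that
\begin{equation}\label{eq:edge}
T_{uv}\ge-4\lambda^2p\,(w_va_v)^p.
\end{equation}
We may assume that $T_{uv}<0$. Then
\[
w_v^pa_v^{p-1}<w_u^pa_u^{p-1}\le e^{\lambda p}w_v^pa_u^{p-1}.
\]
This bounds both factors of $T_{uv}$. First, $a_u\ge e^{-\lambda p/(p-1)}a_v\ge(1-2\lambda)a_v$, so $a_v-a_u\le2\lambda a_v$. Second, since $a_u\le a_v$ and $\lambda p\le1$,
\[
w_u^pa_u^{p-1}-w_v^pa_v^{p-1}\le(e^{\lambda p}-1)\,w_v^pa_v^{p-1}\le2\lambda p\,w_v^pa_v^{p-1}.
\]
Multiplying these two bounds proves \eqref{eq:edge}.

Each vertex has $c(v)\le6\Lambda$. By \eqref{eq:edge} and \eqref{eq:params}, the sum in \eqref{eq:energy} is therefore at least $-24\Lambda\lambda^2p\|a\|_w^p\ge-\frac12\|a\|_w^p$. So $\frac12\|a\|_w^p\le\|g\|_w\|a\|_w^{p-1}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:locality}}

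Let $\widehat E$ be the edge set of $B_G(o,R)$. Adding isolated vertices does not affect the process on the other vertices, so we regard the local run as the process on $(V,\widehat E)$. We mark all of its variables with hats. Claim~\ref{clm:load} applies to both runs. Let
\[
\delta^i=Y^i-\widehat Y^i,\qquad F=3e^{I-\lambda R}.
\]

\begin{claim}\label{clm:step}
For $1\le i\le I$, we have $\|\delta^i\|_w\le4\|\delta^{i-1}\|_w+2\|\delta^{i-2}\|_w+2F$.
\end{claim}
\begin{proof}
Subtracting the two versions of \eqref{eq:price} gives
\begin{equation}\label{eq:diff}
\delta^i_v=b_v+L^i_v-\widehat L^i_v,\qquad\text{where }b_v=\delta^{i-1}_v+y^{i-1}_v-\widehat y^{\,i-1}_v.
\end{equation}
Clipping is $1$-Lipschitz, so $|b_v|\le2|\delta^{i-1}_v|+|\delta^{i-2}_v|$. The difference of the loads has three parts.
\begin{itemize}
\item \textbf{Common edges.} Let $uv\in\widehat E$. By the mean value theorem, $x^i_{uv}-\widehat x^{\,i}_{uv}=-c_{uv}(\delta^i_u+\delta^i_v)$ for some $c_{uv}$ with $0\le c_{uv}\le\Lambda\max\{x^i_{uv},\widehat x^{\,i}_{uv}\}$. Set $c_{uv}=0$ on $E\setminus\widehat E$. By Claim~\ref{clm:load}, $c(v)\le6\Lambda$ for all $v$.
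\item \textbf{Slacks.} In the same way, $s^i_v-\widehat s^{\,i}_v=-\gamma_v\delta^i_v$ for some $\gamma_v\ge0$.
\item \textbf{Missing edges.} Let $f_v$ be the sum of $x^i_e$ over the edges $e\in E\setminus\widehat E$ at $v$. By Claim~\ref{clm:load}, $0\le f_v\le3$. Both endpoints of a missing edge are at distance at least $R$ from $o$. So $\|f\|_w\le3n^{1/p}e^{-\lambda R}\le F$, by \eqref{eq:params}.
\end{itemize}
Equation~\eqref{eq:diff} now reads
\[
\big(1+\gamma_v+c(v)\big)\,\delta^i_v=b_v+f_v-\sum_{u:\,uv\in E}c_{uv}\delta^i_u.
\]
Taking absolute values and dropping $\gamma_v$, we get
\[
|\delta^i_v|+\sum_{u:\,uv\in E}c_{uv}\big(|\delta^i_v|-|\delta^i_u|\big)\le2|\delta^{i-1}_v|+|\delta^{i-2}_v|+f_v.
\]
The claim follows from Lemma~\ref{lem:resolvent} and the triangle inequality.
\end{proof}

The coefficients $c_{uv}$ depend on the step and on the two runs, but the norm does not. We can therefore iterate Claim~\ref{clm:step}.

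\begin{proof}[Proof of Lemma~\ref{lem:locality}]
We show that $\|\delta^i\|_w\le5^iF$ for all $i\ge0$. We have $\delta^{-1}=\delta^0=0$, and so $\|\delta^1\|_w\le2F$. For $i\ge2$, the induction step follows from $4\cdot5^{i-1}+2\cdot5^{i-2}+2\le5^i$. Finally, $\lambda R\ge4I+\ln\Lambda$, and hence
\[
|\delta^i_o|\le5^IF\le\frac3\Lambda\Big(\frac5{e^3}\Big)^I\le\frac3{\Lambda\,4^I}\le\frac1{2\Lambda I}.
\]
The last step uses $I\ge18$.
\end{proof}

\section{Rounding in Bipartite Graphs}\label{sec:round}

It remains to make the matching integral. We sample, and then repeatedly halve the degrees along paths and cycles. This method is known \cite{HKP01,AKO18,Fis20}. We include the argument in order to track its dependence on $\eps$.

\begin{lemma}\label{lem:round}
Let $1/n\le\eps\le1/2$, and let $x$ be a fractional matching of a bipartite graph with $|x|\ge1/2$. In $O(\eps^{-1}\log^2(\eps^{-1}\log n)\log^*n)$ rounds, one can find a matching of size at least $(1-3\eps)|x|$ with probability at least $1-1/n$.
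\end{lemma}
\begin{proof}
Let $Q=2^q$ be the least power of two that is at least $24\eps^{-2}\ln n$. Independently for each edge $e$, take $\mathrm{Binomial}(Q,(1-\eps)x_e)$ parallel copies of $e$. By Proposition~\ref{prop:chernoff}, a given vertex has degree above $Q$ with probability at most $e^{-\eps^2Q/6}\le n^{-4}$. The expected number of copies is $(1-\eps)Q|x|\ge Q/4$, so there are fewer than $(1-\eps)^2Q|x|$ copies with probability at most $e^{-\eps^2Q/8}\le n^{-3}$. Assume that none of these events occurs.

Let $h=\lceil2q/\eps\rceil$. Consider a bipartite multigraph of maximum degree at most $2d$. Split each vertex into at most $d$ vertices of degree at most two. The result is a disjoint union of paths and even cycles. In every component with $t>h$ edges, delete the edges given by Proposition~\ref{prop:spaced}. There are at most $t/h+1\le2t/h$ of them. Every remaining component is a path or an even cycle with at most $2h$ edges, and it selects a matching that contains at least half of its edges. After the split is undone, the selected edges have maximum degree at most $d$. They form at least a $\frac12(1-2/h)$ fraction of the edges that we started with.

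After $q$ such halvings, we have a matching of size at least $(1-2/h)^q(1-\eps)^2|x|\ge(1-3\eps)|x|$. The number of rounds is $O(qh\log^*n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large and that the graph has an edge. Apply Theorem~\ref{thm:upper} with $\Delta=n$, and then Lemma~\ref{lem:round}, both with accuracy $\eps/4$. The result is a matching of size at least $(1-\eps)\mu$. Since $\eps\le1/\log n$, the first stage takes $O(\sqrt{\log n}/\eps)$ rounds. Since $\eps\ge1/\log^cn$, the second takes $O(\eps^{-1}(\log\log n)^2\log^*n)$ rounds, which is smaller. The lower bound is Theorem~\ref{thm:lower} with $\Delta=n$, because $\log(\eps^{-1}\log n)=O(\log\log n)$.
\end{proof}

\end{document}
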